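\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\par\noindent{\bf #1.}\ }{\hfill$\Box$\par\bigskip}
\def\eps{\varepsilon}
\def\F{{\mathbb F}}
\def\Z{{\mathbb Z}}
\def\Gr{{\mathbf G}}
\def\G{\Gamma}

\title{Sumsets of invariant sets and Waring's problem modulo a prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
Annotation.
\end{center}

{\it \small
Let $\G$ be a multiplicative subgroup of $\F_p$ of size $p^{1/L}$. Suppose that $\G$ contains a fixed integer $g\ge 2$, or at least one nontrivial additive quadruple. We prove that $\G$ is an additive basis of order $L^{1+o(1)}$. The order is always at least $L$, and earlier upper bounds in terms of $L$ are exponential. We also show that every $\G$--invariant set $Q$ of size $p^{o(1)}$ has $|Q\pm Q|=|Q|^{2-o(1)}$. In any finite abelian group we prove the polynomial Freiman--Ruzsa conjecture for sets invariant under a fixed dilation. All three results follow from one entropy inequality.
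}

\section{Introduction}

From a subset $A$ of an abelian group one can form the sumset $A+A$ and the intersections $A\cap(x-A)$, which are the fibres of the addition map. Shkredov \cite{Sh} connected sumsets with intersections of translates by means of weighted inequalities and eigenvalues. He applied this to the energy, the doubling and the basis order of multiplicative subgroups. Here we iterate both operations and measure the outcome by entropy. The simplest consequence is that every nonempty set $Q\subseteq\F_p$, $p>2$, which is closed under multiplication by $2$ satisfies
$$
 |Q+Q|\ge |Q|^{2-\eps}\,,\qquad\mbox{provided that}\quad |Q|\le p^{\theta(\eps)}\,.
$$

Our main application is to Waring's problem. For a subgroup $\G\subseteq\F_p^*$, $|\G|>1$, let $W(\G)$ be the least $k$ such that the $k$--fold sumset $k\G$ equals $\F_p$. Put
$$
 L=\frac{\log p}{\log|\G|}\,.
$$
Counting sums gives $W(\G)\ge L$, and the question is how close this is to the truth. For $L$ near $2$ it was studied in \cite{SS,Sh,Sh2}. For large $L$ we recall two results. The first is due to Glibichuk and Konyagin \cite{GK}, see also \cite{BGK,CP}.

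\begin{theorem}\label{t:GK}
One has $W(\G)\ll 4^L$.
\end{theorem}

The second was proved by Konyagin \cite{K}.

\begin{theorem}\label{t:K}
If $|\G|\ge\log p$, then $W(\G)\ll_\eps(\log p)^{2+\eps}$.
\end{theorem}

The exponential in Theorem \ref{t:GK} comes from the incidence and sum--product methods, in which each doubling of an invariant set gains a fixed power of $|\G|$. Even the sharp Szemer\'edi--Trotter theorem in $\F_p$ \cite{Lewko,MX} gives only $|Q+Q|\gg\min\{|Q||\G|^{1/2},p\}$ for $\G$--invariant $Q\subseteq\F_p^*$. In the classical case of the powers of $2$, the best bound we know in the literature is $O(\min\{4^L,\log p\})$, the second term coming from binary expansion.

A {\it nontrivial additive quadruple} is a solution of $a+b=c+d\neq0$ with $a\notin\{c,d\}$. A subgroup contains one as soon as its additive energy exceeds $3|\G|^2$. We show that a single such quadruple determines the exponent in Waring's problem.

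\begin{theorem}\label{t:main}
Let $\G\subseteq\F_p^*$ be a subgroup, $|\G|>1$. Suppose that $\G$ contains a nontrivial additive quadruple, or the residue of an integer $g\ge2$. Then for every $\eps>0$
\begin{equation}\label{f:Waring}
 L\le W(\G)\le C_\eps L^{1+\eps}\,.
\end{equation}
Moreover, every nonempty $\G$--invariant set $Q\subseteq\F_p$ satisfies
\begin{equation}\label{f:Q1}
 |Q+Q|\ge|Q|\cdot\min\{|Q|,p/|Q|\}^{c}\,,
\end{equation}
and
\begin{equation}\label{f:Q2}
 |Q\pm Q|\ge|Q|^{2-\eps}\qquad\mbox{if}\quad |Q|\le p^{\theta(\eps)}\,.
\end{equation}
The positive constants $c,C_\eps,\theta(\eps)$ do not depend on $p$ or $\G$. In the second case they may depend on $g$.
\end{theorem}

Inequality (\ref{f:Q1}) is a special case of a structural result.

\begin{theorem}\label{t:PFR}
Let $g\ge2$, and let $\Gr$ be a finite abelian group of order coprime to $g$. Let $Q\subseteq\Gr$ be a nonempty set preserved by the map $x\mapsto gx$, and let $|Q+Q|\le K|Q|$. Then $Q$ is covered by at most $K^{C}$ cosets of a subgroup of size at most $K^{C}|Q|$, where $C$ depends only on $g$.
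\end{theorem}

In a group of exponent $q$ the dilation by $q+1$ is trivial. So Theorem \ref{t:PFR} contains the theorem of Gowers, Green, Manners and Tao \cite{GGMT1,GGMT2} on Marton's conjecture, with a worse dependence on $q$. For arbitrary sets in arbitrary abelian groups, Raghavan \cite{R} obtained the bound $K^{O(\log\log K)}$, with convex coset progressions in place of subgroups.

Some hypothesis on $\G$ is needed in Theorem \ref{t:main}, as $\G=\{\pm1\}$ shows. We expect that $|\G|\ge\log p$ is enough for (\ref{f:Waring}), but we do not prove this. We treat the subgroups described in Definition \ref{d:rel} below.

The method grows out of \cite{GGMT1,GGMT2}. From these papers we take the minimization of entropic doubling, the fibring inequality, the approximate independence of row and column sums, and the use of the Balog--Szemer\'edi--Gowers lemma on weighted sums. Minimizers in groups of unbounded torsion were studied in \cite{R}. In such groups the obstacle is that discrete Gaussians are nearly minimal. Our new step shows that near a minimizer, sums with integer coefficients up to $n$ must gain entropy of order $\log n$ times the doubling, as they do for Gaussians. On the other hand, a relation in $\G$ expresses all these integers, up to a common factor, by $(\log n)^{O(1)}$ elements of $\pm\G$. For invariant distributions the two facts are incompatible.

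The argument survives when a linear function of the entropy is subtracted from the doubling, and this gives the sharp exponents. Related results are Cohen's theorem on sets in $\F_2^n$ with $|A+A|\le|A|^{2-\eta}$ \cite{C}, and the growth of entropy under convolution for measures on the circle invariant under multiplication by $g$ \cite{LMP}.

Sections \ref{s:def} and \ref{s:prel} contain notation and auxiliary lemmas. Sums and fibres are treated in section \ref{s:fibres}, and the main inequality is proved in section \ref{s:main}. Theorems \ref{t:main} and \ref{t:PFR} are derived in sections \ref{s:app1} and \ref{s:app2}.

\section{Definitions}\label{s:def}

Let $\Gr$ be a finite abelian group of exponent $q>1$, and let $\G$ be a subgroup of $(\Z/q\Z)^*$. It acts on $\Gr$ by dilations. The main case is $\Gr=\F_p$. Logarithms are to base $2$.

\begin{definition}\label{d:rel}
Let $u,v\in\Z[z_1^{\pm1},\dots,z_r^{\pm1}]$ be nonzero, and suppose that $|v|\le C_0|u|$ on the torus $|z_1|=\dots=|z_r|=1$ for some $C_0$. We say that $\G$ has a relation of type $(u,v)$ if there is $\gamma\in\G^r$ such that $u(\gamma)=0$ and $v(\gamma)$ is invertible in $\Z/q\Z$.
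\end{definition}

If $g\in\G$, $g\ge2$, we take $u=z-g$ and $v=1$. The same works for a root of any integer polynomial without zeros on the unit circle. If $\G\subseteq\F_p^*$ contains a nontrivial quadruple $a+b=c+d$, we take $(x,y,z)=(c/a,d/a,b/a)$ and
$$
 u=1+z-x-y\,,\qquad v=(1-x)(1-y)(1+z)\,.
$$
On the torus $v=u+xyz\overline{u}$, so $|v|\le2|u|$. Thus both hypotheses of Theorem \ref{t:main} are covered. {\it From now on $\G$ has a relation of a fixed type $(u,v)$. Constants may depend on this type, but not on $\Gr$ or $\G$.}

We write $H$ for Shannon entropy, $I$ for mutual information, and $U_Q$ for the uniform distribution on $Q$. A {\it family} $A$ is a Borel probability measure on the compact simplex of all distributions on $\Gr$. We think of it as a random distribution $\mu$, called a {\it member} of $A$, and put $H(A)=\mathbb{E}H(\mu)$. A single distribution is also regarded as a family.

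The family $A+B$ is the law of $\mu*\mu'$, where $\mu,\mu'$ are independent members of $A,B$. We write $kA$ for the sum of $k$ copies of $A$. In contrast, $A^{(k)}$ denotes the law of the $k$th convolution power of one member. Put
$$
 d(A,B)=H(A+B)-\tfrac12H(A)-\tfrac12H(B)\,,
$$
$$
 d(A)=d(A,A)\,,\qquad d_0(A)=H(A^{(2)})-H(A)\,.
$$
None of these quantities changes when members are translated. A family is {\it invariant} if it is preserved by the dilations from $\pm\G$. Its members need not be preserved.

An {\it array} of length $m$ consists of a random tuple of distributions $(\mu_1,\dots,\mu_m)$, whose law is preserved by simultaneous dilations from $\pm\G$, and of a vector $\mathbf A=(A_1,\dots,A_m)$ sampled from $\mu_1\times\dots\times\mu_m$. The letter $A_i$ also denotes the law of $\mu_i$, which is an invariant family. {\it Entropies and mutual informations involving arrays are always conditioned on all the members $\mu_i$.} An array is {\it free over} $A$ if the $\mu_i$ are independent members of $A$. It is {\it diagonal over} $A$ if they all equal one member of $A$.

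Let $\ell_1,\dots,\ell_m$ be a $\Z$--basis of the integer linear forms in $m$ variables. The $j$th {\it piece} $P_j$ of the array is the law of the conditional distribution of $\ell_j(\mathbf A)$, given the members and $\ell_1(\mathbf A),\dots,\ell_{j-1}(\mathbf A)$. Dilations commute with linear forms, so the pieces are invariant families. By the chain rule
\begin{equation}\label{f:chain}
 \sum_j H(P_j)=\sum_i H(A_i)\,.
\end{equation}
For example, take $\mu_1=\mu_2=U_Q$ and the basis $x_1+x_2,\,x_1$. Then the first piece lives on $Q+Q$, and the members of the second are uniform on the sets $Q\cap(x-Q)$.

\section{Preliminaries}\label{s:prel}

For independent $\Gr$--valued random variables we have (see \cite{KV,Ru,T})
$$
 \max\{H(X),H(Y)\}\le H(X+Y)\le H(X)+H(Y)\,,
$$
\begin{equation}\label{f:KV}
 H(X+Y+Z)+H(Z)\le H(X+Z)+H(Y+Z)\,,
\end{equation}
\begin{equation}\label{f:Ruzsa}
 H(X-Y)+H(Z)\le H(X+Z)+H(Y+Z)\,.
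\end{equation}
Also, $H(\mu*\mu)=H(\mu)$ only if $\mu$ is uniform on a coset of a subgroup \cite{T}.

Averaging over members, we see that the sequences $H(kA)$ and $H(A^{(k)})$ are nondecreasing and concave in $k$. On invariant families $d(A,B)$ satisfies the triangle inequality, and
$$
 |H(A)-H(B)|\le2d(A,B)\,,\qquad 0\le d(A)\le\min\{H(A),\log|\Gr|-H(A)\}\,.
$$

The next lemma handles sums of dependent variables.

\begin{lemma}\label{l:dep}
Let $Y_1,\dots,Y_k$ have any joint distribution. Let $B_1,\dots,B_k$ be independent of them and of each other. Then
$$
 H\Big(\sum_i Y_i+\sum_i B_i\Big)\le H\Big(\sum_i B_i\Big)+\sum_i\big(H(Y_i+B_i)-H(B_i)\big)\,.
$$
\end{lemma}
\begin{proof}
The left side minus $H(\sum B_i)$ equals $I(\sum Y_i:\sum(Y_i+B_i))$. By data processing this is at most
$$
 I\big((Y_i)_i:(Y_i+B_i)_i\big)=H\big((Y_i+B_i)_i\big)-\sum_iH(B_i)\,.
$$
It remains to use subadditivity.
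\end{proof}

We need the entropic Balog--Szemer\'edi--Gowers lemma in the form of \cite{GGMT1}.

\begin{lemma}\label{l:BSG}
Let $Y,Y'$ have any joint distribution, and let $Z=Y+Y'$. Let $Y_1,Y_2$ be conditionally independent copies of $Y$ given $Z$. Then
$$
 H(Y_1+Y_2|Z)-H(Y|Z)\le 3I(Y:Y')+2H(Z)-H(Y)-H(Y')\,.
$$
\end{lemma}
\begin{proof}
Put $Y_i'=Z-Y_i$ and $T=Y_1-Y_2'=Y_2-Y_1'$. By submodularity
$$
 H(T)+H(T,Y_1,Y_1')\le H(T,Y_1)+H(T,Y_1')\le2H(Y)+2H(Y')\,.
$$
The second term on the left equals $2H(Y,Y')-H(Z)$. Hence
$$
 H(Y_1+Y_2|Z)\le H(T)\le H(Z)+2I(Y:Y')\,.
$$
Now subtract $H(Y|Z)=H(Y,Y')-H(Z)$.
\end{proof}

The relation in $\G$ is used only through the following lemma. The approximate division by $u$ in its proof resembles the construction of summable homoclinic points for atoral polynomials in \cite{LSV}.

\begin{lemma}\label{l:AP}
For every integer $\nu\ge1$ there is an invertible $\lambda\in\Z/q\Z$ such that each residue $j\lambda$, $0\le j\le2^\nu$, is a sum of $O(\nu^r)$ elements of $\pm\G$.
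\end{lemma}
\begin{proof}
Let $M$ be the maximum of $|u|^2$ on the torus, let $u^*(z)=u(z_1^{-1},\dots,z_r^{-1})$, and fix an integer $J\ge2C_0^2M$. The Laurent polynomial
$$
 f=v^{2\nu}\,\frac{u^*}{M}\sum_{0\le i<J\nu}\Big(1-\frac{uu^*}{M}\Big)^i
$$
has real coefficients, and all its exponents are $O(\nu)$. On the torus
$$
 |v^{2\nu}-uf|=\Big(|v|^2\big(1-|u|^2/M\big)^J\Big)^\nu\le2^{-\nu}\,,
$$
because $y(1-y)^J\le1/J$ for $0\le y\le1$. So all coefficients of $v^{2\nu}-uf$ are at most $2^{-\nu}$ in absolute value.

Let $f_j$ be obtained from $jf$ by rounding each coefficient to a nearest integer. Then
$$
 jv^{2\nu}-uf_j=j(v^{2\nu}-uf)+u(jf-f_j)
$$
has $O(\nu^r)$ nonzero coefficients, and they are integers of size $O(1)$. Its value at $\gamma$ is $j\lambda$, where $\lambda=v(\gamma)^{2\nu}$.
\end{proof}

\section{Sums and fibres}\label{s:fibres}

We begin with the fibring inequality of \cite{GGMT1,GGMT2}, stated for families.

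\begin{lemma}\label{l:fibring}
Let $\mathbf A^1,\dots,\mathbf A^s$ be independent arrays of length $m$, with sum $\mathbf W$. Let $P^i_j$ be their pieces with respect to the same basis. Then
$$
 \sum_jH(A^1_j+\dots+A^s_j)-\sum_jH(P^1_j+\dots+P^s_j)
 \ge I\big(\mathbf W:\ell_1(\mathbf A^1),\dots,\ell_1(\mathbf A^s)\,\big|\,\ell_1(\mathbf W)\big)\,.
$$
\end{lemma}
\begin{proof}
Denote the right side by $I$, and let $T_j$ be the list of all $\ell_l(\mathbf A^i)$ with $l\le j$. The first sum equals
$$
 H(\mathbf W)=H(\ell_1(\mathbf W))+H(\mathbf W|T_1)+I\,.
$$
The chain rule and further conditioning give $H(\mathbf W|T_1)\ge\sum_{j\ge2}H(\ell_j(\mathbf W)|T_{j-1})$. Since the arrays are independent, $H(\ell_j(\mathbf W)|T_{j-1})=H(P^1_j+\dots+P^s_j)$ for every $j\ge1$.
\end{proof}

Next we check that pieces stay close to the original family.

\begin{lemma}\label{l:close}
Let $X$ be an invariant family. Suppose that the entries of an array satisfy $d(A_i,X)\le Kd(X)$. Then its pieces satisfy $d(P_j,X)\le K'd(X)$, where $K'$ depends only on $K$ and the basis.
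\end{lemma}
\begin{proof}
Write $\ell_j(\mathbf A)$ as a sum of $k$ terms $\pm A_i$, with repetitions. Apply Lemma \ref{l:dep}, sampling $B_1,\dots,B_k$ from independent members of $X$. We have $H(A_i+X)-H(X)\le2Kd(X)$ and $H(kX)\le H(X)+kd(X)$. Conditioning does not increase entropy, so
$$
 H(P_j)\le H(P_j+X)\le H(X)+k(1+2K)d(X)\,.
$$
By (\ref{f:chain}) we have $\sum_jH(P_j)\ge mH(X)-2mKd(X)$. Together with the upper bounds this gives $H(P_j)\ge H(X)-O(d(X))$ for each $j$, and the lemma follows.
\end{proof}

\section{The main inequality}\label{s:main}

\begin{proposition}\label{p:main}
Let $-1<\alpha<1$. There are $C,\eta>0$, depending only on $u,v,\alpha$, with the following property. For every invariant family $X$ with $d(X)>0$ there is an invariant family $A$ such that $d(A,X)\le Cd(X)$ and
$$
 d(A)\le(1-\eta)\,d(X)+\alpha\big(H(A)-H(X)\big)\,.
$$
\end{proposition}
\begin{proof}
Put $d=d(X)$, $h_k=H(kX)$ and $\Psi(h)=d+\alpha(h-h_1)$. Write $\psi(A)=\Psi(H(A))$ and
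$$
 \delta(A,B)=d(A,B)-\tfrac12\psi(A)-\tfrac12\psi(B)\,.
$$
Suppose that the assertion fails. Then
\begin{equation}\label{f:min}
 \delta(A,A)\ge-\eta d\qquad\mbox{for all invariant $A$ with $d(A,X)\le Cd$.}
\end{equation}

{\it Choice of parameters.} For real $s$ put
$$
 \Phi_s(h)=h+\Psi(h)\int_0^se^{\alpha y}\,dy\,.
$$
These maps are affine and increasing, $\Psi(\Phi_s(h))=e^{\alpha s}\Psi(h)$, and $\Phi_s\circ\Phi_{s'}=\Phi_{s+s'}$. For $|\rho|\le1$ there is a number $s(\rho)$, of the same sign as $\rho$, such that $\Phi_{s(\rho)}(h)=h+\rho\Psi(h)$. Put $a=s(1)$, so that $e^{\alpha a}=1+\alpha$.

Choose an integer $b\ge1$ such that
$$
 \sigma:=(1-\alpha)\sum_{0\le i<b}(1+\alpha)^i-2>0\,.
$$
This is possible: the series diverges for $\alpha\ge0$, and for $\alpha<0$ its sum is $1/|\alpha|$. Put
$$
 \kappa=\min\Big\{1,\frac{\sigma}{2^b(1+\alpha)}\Big\}\,,\qquad \rho=\frac{\kappa}{2+\alpha\kappa}\in(0,1)\,.
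$$
Choose an integer $w\ge1$ with $2^{1-w}\le1+\alpha$. Let $k\ll\nu^r$ be a power of two which bounds the number of summands in Lemma \ref{l:AP}. Fix $\nu$ so large that
\begin{equation}\label{f:nu}
 \nu s(\rho)+s(-1)-a>(w+1)a\log(2k)\,.
\end{equation}
Put $n=2^\nu$ and $m=2^n$. All these parameters depend only on $u,v,\alpha$.

Every family to which we apply (\ref{f:min}) is obtained from $X$ by passing to pieces a bounded number of times, with bounded bases. By Lemma \ref{l:close} we can fix $C$ so that (\ref{f:min}) applies to all of them. The signs $\approx$, $\lesssim$, $\gtrsim$ allow an additive error $O(\eta d)$, with a constant depending only on $u,v,\alpha$. The number $\eta$ is chosen last.

{\it Step 1. Pieces are nearly extremal.} Let $A,B$ be two of our families. Consider arrays $(A,B)$ and $(B,A)$, with all four members independent, and the basis $x_1+x_2,\,x_1$. Both first pieces equal $A+B$. Let $F$ be the second piece of the first array. The other second piece is obtained from $-F=F$ by translating members. So Lemma \ref{l:fibring} and (\ref{f:chain}) give
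$$
 2d(A,B)\ge d(A+B)+d(F)\,.
$$
As $\Psi$ is affine, $\psi(A+B)+\psi(F)=\psi(A)+\psi(B)$. By (\ref{f:min}) we obtain
\begin{equation}\label{f:pair}
 \delta(A,B)\ge-\eta d\,.
\end{equation}

Call $A$ {\it tight} if $\delta(A,A)\approx0$. The family $X$ is tight. Take two independent arrays of length $m'$ over a tight family $A$, each of them free or diagonal. Let $P_j$ and $P_j'$ be their pieces. Lemma \ref{l:fibring} and (\ref{f:chain}) give $\sum_j\delta(P_j,P'_j)\le m'\delta(A,A)$. In view of (\ref{f:pair}),
\begin{equation}\label{f:tight}
 \delta(P_j,P'_j)\approx0\qquad\mbox{for every }j\,.
\end{equation}
Taking arrays of the same kind, we see that all these pieces are tight. In particular $2A$ is tight. Since $H(2A)\approx H(A)+\psi(A)$, induction gives, for bounded $i$,
\begin{equation}\label{f:growth}
 H(2^iA)\approx\Phi_{ia}(H(A))\,.
\end{equation}

{\it Step 2. Members of a tight family have large doubling.} We claim that for tight $R$
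\begin{equation}\label{f:d0}
 d_0(R)\gtrsim\kappa\,\psi(R)\,.
\end{equation}
Put $x=H(2^bR)-H(R)$ and $y=H(R^{(2^b)})-H(R)$. Take a basis which starts with the sum of all coordinates. Then $2^bR$ and $R^{(2^b)}$ are the first pieces of a free and of a diagonal array over $R$. By (\ref{f:tight})
$$
 x-y\le2d\big(2^bR,R^{(2^b)}\big)\approx2\psi(R)+\alpha(x+y)\,.
$$
By (\ref{f:growth}) we have $x\approx\psi(R)\sum_{i<b}(1+\alpha)^i$. Hence $(1+\alpha)y\gtrsim\sigma\psi(R)$. Concavity gives $y\le2^bd_0(R)$, and $\psi(R)\approx d(R)\ge0$. This proves (\ref{f:d0}).

{\it Step 3. Weighted sums are nearly independent.} Let $(X_x)$, $x\in\{0,1\}^n$, be a free array over $X$. Put
$$
 S=\sum_xX_x\,,\qquad Z_j=\sum_x(x_1+\dots+x_j)X_x\,,\qquad \varphi_j=H(Z_j|S)\,.
$$
Let $2j\le n$ and $Z'_j=Z_{2j}-Z_j$. Permuting the coordinates of the cube shows that $H(Z'_j|S)=\varphi_j$. We claim that
\begin{equation}\label{f:ind}
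 I(Z_j:Z'_j\,|\,S)\approx0\,.
\end{equation}

Split the array according to $(x_1,\dots,x_j)$ into $2^j$ independent free arrays of length $m'=2^{n-j}$. Apply Lemma \ref{l:fibring} to them, with $\ell_1$ the sum of all coordinates. Here $\ell_1(\mathbf W)=S$. The variable $Z_j$ is a function of the totals of the $2^j$ arrays, and $Z'_j$ is a function of $\mathbf W$. So the left side of (\ref{f:ind}) is at most
$$
 m'H(2^jX)-\sum_{l}H(2^jP_l)\approx m'\Phi_{ja}(H(X))-\sum_l\Phi_{ja}(H(P_l))\,,
$$
where we used (\ref{f:growth}) for $X$ and for the tight pieces $P_l$. The last expression is zero by (\ref{f:chain}), since $\Phi_{ja}$ is affine.

{\it Step 4. A lower bound for $\varphi_n$.} The coefficients of the forms $S,Z_{2j},Z_j$ at the vertices $0,e_1,e_{j+1}$ make up a matrix of determinant $\pm1$. Thus these forms begin a $\Z$--basis. Let $R$ be the third piece, that is, $Z_j$ given $S$ and $Z_{2j}$. It is tight by Step 1. Apply Lemma \ref{l:BSG} to $Z_j,Z'_j$, conditionally on the members and on $S$, and average. By (\ref{f:ind})
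$$
 d_0(R)\lesssim2(\varphi_{2j}-\varphi_j)\,,\qquad H(R)\approx2\varphi_j-\varphi_{2j}\,.
$$
Now (\ref{f:d0}) gives
$$
 2(\varphi_{2j}-\varphi_j)\gtrsim\kappa\Psi(\varphi_j)-\kappa\alpha(\varphi_{2j}-\varphi_j)\,.
$$
In other words, $\varphi_{2j}\gtrsim\varphi_j+\rho\Psi(\varphi_j)=\Phi_{s(\rho)}(\varphi_j)$. Also
$$
 \varphi_1=2h_{m/2}-h_m\approx\Phi_{s(-1)}(h_{m/2})\,.
$$
Using $j=1,2,4,\dots,n/2$ and (\ref{f:growth}), we get
\begin{equation}\label{f:lower}
 \varphi_n\gtrsim\Phi_{s_1}(h_1)\,,\qquad s_1=(n-1)a+s(-1)+\nu s(\rho)\,.
\end{equation}

{\it Step 5. An upper bound for $\varphi_n$.} The coefficients of $Z_n$ lie between $0$ and $2^\nu$. By Lemma \ref{l:AP}
$$
 \lambda Z_n=Y_1+\dots+Y_k\,,\qquad Y_i=\sum_x\gamma_{i,x}X_x\,,\qquad \gamma_{i,x}\in\pm\G\cup\{0\}\,.
$$
The members of the array are independent and $X$ is invariant. So the distribution of $Y_i$, given the members, has the law $m_iX$ for some $m_i\le m$. Put $l=(2k)^w$. Apply Lemma \ref{l:dep}, sampling the $B_i$ from independent members of $mlX$. As $\lambda$ is invertible and $h_1,h_2,\dots$ is nondecreasing and concave,
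$$
 \varphi_n\le H(\lambda Z_n)\le h_{mkl}+k\,(h_{m(l+1)}-h_{ml})\le h_{mkl}+\frac{2k}{l}\,(h_{ml}-h_{ml/2})\,.
$$
By (\ref{f:growth})
$$
 h_{2mkl}-h_{mkl}\approx(1+\alpha)^{\log(2k)}(h_{ml}-h_{ml/2})\,,
$$
and $(1+\alpha)^{\log(2k)}\ge(2k)^{1-w}=2k/l$. Therefore
\begin{equation}\label{f:upper}
 \varphi_n\lesssim h_{2mkl}\approx\Phi_{s_2}(h_1)\,,\qquad s_2=\big(n+(w+1)\log(2k)\big)a\,.
\end{equation}

By (\ref{f:nu}) we have $s_1>s_2$. But (\ref{f:lower}) and (\ref{f:upper}) give $d\int_{s_2}^{s_1}e^{\alpha y}\,dy=O(\eta d)$. For small $\eta$ this is a contradiction.
\end{proof}

The case $\alpha=0$ gives a structure theorem.

\begin{corollary}\label{c:structure}
For every invariant family $X$ there is a subgroup $V\subseteq\Gr$ with $d(X,U_V)\ll d(X)$.
\end{corollary}
\begin{proof}
Take $C,\eta$ from Proposition \ref{p:main} with $\alpha=0$. The invariant families form a compact set in the weak topology, and
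$$
 \tau(A)=d(A)+\frac{\eta}{2C}\,d(A,X)
$$
is continuous on it. Let $A$ minimize $\tau$. If $d(A)>0$, then the proposition and the triangle inequality give $A'$ with $\tau(A')\le\tau(A)-\eta d(A)/2$. Hence $d(A)=0$, and $\tau(A)\le\tau(X)$ gives $d(A,X)\ll d(X)$.

The function $d(\mu,\mu')$ is continuous and nonnegative. So it vanishes for all $\mu,\mu'$ in the support of $A$, including $\mu=\mu'$. Thus each such $\mu$ is uniform on a coset of a subgroup. Choose one with $d(\mu,X)\le d(A,X)$.
\end{proof}

\section{Applications : multiplicative subgroups}\label{s:app1}

In this section $\Gr=\F_p$ and $t=|\G|>1$. For a family $X$ put
$$
 M(X)=\min\{H(X),\log p-H(X)\}\,.
$$
Always $d(X)\le M(X)$. For invariant families this trivial bound is close to the truth.

\begin{theorem}\label{t:entropy}
There is $c>0$ such that $d(X)\ge cM(X)$ for every invariant family $X$. For every $\eps>0$ there is $\theta>0$ such that
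$$
 d(X)\ge(1-\eps)M(X)\qquad\mbox{whenever}\quad M(X)\le\theta\log p\,.
$$
\end{theorem}
\begin{proof}
The only additive subgroups are $\{0\}$ and $\F_p$. Their distances from $X$ are $H(X)/2$ and $(\log p-H(X))/2$. So Corollary \ref{c:structure} gives the first assertion.

Let $F$ be either of the functions $H$ and $\log p-H$. For $0<\theta\le1/2$ let $\beta(\theta)$ be the infimum of $d(X)/F(X)$. It is taken over all $p$, all $\G$ with a relation of type $(u,v)$, and all invariant $X$ with $0<F(X)\le\theta\log p$. As $\theta$ decreases to zero, $\beta(\theta)$ increases to a limit $\beta\in[c,1]$. We must show that $\beta=1$.

Suppose that $\beta<1$. Take $C,\eta$ from Proposition \ref{p:main}, with $\alpha=\beta$ if $F=H$ and $\alpha=-\beta$ otherwise. Given $\zeta>0$, choose $\theta$ with $\beta(\theta)\ge\beta-\zeta$. Then choose $X$ with
$$
 0<F(X)\le\frac{\theta\log p}{1+2C}\,,\qquad d(X)\le(\beta+\zeta)F(X)\,.
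$$
The family $A$ given by the proposition has
$$
 F(A)\le F(X)+2Cd(X)\le(1+2C)F(X)\le\theta\log p\,.
$$
Hence
$$
 (\beta-\zeta)F(A)\le d(A)\le\beta F(A)+(\zeta-\eta c)F(X)\,.
$$
It follows that $\eta c\le(2+2C)\zeta$, which is false for small $\zeta$.
\end{proof}

Let $Y_N$ be the sum of $N$ independent uniformly distributed elements of $\G$.

\begin{corollary}\label{c:walk}
For every $\eps>0$ there is $N\ll_\eps L^{1+\eps}$ such that $H(Y_N)\ge\log p-\frac1{100}\log t$.
\end{corollary}
\begin{proof}
Let $X$ have the members $U_\G$ and $U_{-\G}$ with equal probabilities. Put $H_j=H(2^jX)$ and $D_j=\log p-H_j$, so that $H_0=L^{-1}\log p$. Apply Theorem \ref{t:entropy} with a small number $\zeta$ in place of $\eps$, and with $\theta\le1/2$. While $H_j\le\theta\log p$, we have $H_{j+1}\ge(2-\zeta)H_j$. While both $H_j$ and $D_j$ exceed $\theta\log p$, we have $H_{j+1}\ge H_j+c\theta\log p$. After that, $D_{j+1}\le\zeta D_j$. So $D_j\le\frac1{200}\log t$ for some
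$$
 j\le\frac{\log L}{\log(2-\zeta)}+\frac{\log L}{\log(1/\zeta)}+O_\zeta(1)\,.
$$
For small $\zeta$ this gives $k:=2^j\ll_\eps L^{1+\eps/2}$.

It remains to remove the signs. Each member of $kX$ is the distribution of a difference $Y_i-Y'_{k-i}$ of independent sums. Hence $H(Y_k-Y'_k)\ge H_j$. Put $E_i=\log p-H(Y_{ik})$, with $E_0=\log p$. Inequality (\ref{f:Ruzsa}) gives $2E_{i+1}\le D_j+E_i$. Therefore $E_i\le D_j+2^{-i}\log p$. Take $i=\lceil\log(200L)\rceil$ and $N=ik$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Take $N$ from Corollary \ref{c:walk}. The set $B=N\G$ is $\G$--invariant, and $|B|\ge pt^{-1/100}$. Its Fourier transform $\widehat B(\xi)=\sum_{x\in B}e^{-2\pi i\xi x/p}$ is constant on cosets of $\G$. By Parseval's identity, $|\widehat B(\xi)|^2\le p|B|/t$ for $\xi\ne0$. So every residue has at least
$$
 \frac{|B|^4}{p}-\frac{p|B|}{t}\cdot|B|>0
$$
representations as a sum of four elements of $B$. Thus $W(\G)\le4N$, which proves (\ref{f:Waring}).

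Now let $Q$ be $\G$--invariant, and let $X$ have the members $U_Q$ and $U_{-Q}$ with equal probabilities. Then
\begin{equation}\label{f:dQ}
 d(X)=\tfrac12H(U_Q*U_Q)+\tfrac12H(U_Q*U_{-Q})-\log|Q|\,.
\end{equation}
If $|Q+Q|\le K|Q|$, then (\ref{f:Ruzsa}) gives $d(X)\le\frac32\log K$. So (\ref{f:Q1}) follows from the first part of Theorem \ref{t:entropy}. If $|Q|\le p^\theta$, the second part gives $d(X)\ge(1-\eps/2)\log|Q|$. Both entropies in (\ref{f:dQ}) are at most $2\log|Q|$, so both are at least $(2-\eps)\log|Q|$. This proves (\ref{f:Q2}).
\end{proof}

The sum of digits is subadditive. Applying Theorem \ref{t:main} to the powers of $g$, we get the following.

\begin{corollary}
Let $g\ge2$ have multiplicative order $t>1$ modulo $p$. Then every residue class modulo $p$ contains a positive integer whose sum of digits in base $g$ is $O_{g,\eps}\big((\log p/\log t)^{1+\eps}\big)$.
\end{corollary}

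We also obtain a bound for exponential sums. For subgroups with $t\ge\log p$, Konyagin \cite{K} proved it with $\log p$ in place of $L$. When $L$ is bounded, the power saving of \cite{BGK} is much stronger.

\begin{corollary}
For every $\eps>0$ and $\xi\neq0$ one has $|\widehat\G(\xi)|\le t\,(1-c_\eps L^{-1-\eps})$.
\end{corollary}
\begin{proof}
Take $N$ from Corollary \ref{c:walk}. Put $D=\log p-H(Y_N)$ and $\omega=|\widehat\G(\xi)/t|^N$. It is enough to show that $\omega<1/2$. If $t<2^{14}$, then $D\le0.14$, and Pinsker's inequality gives $\omega\le\sqrt{2D\ln2}<1/2$.

Let $t\ge2^{14}$, and suppose that $\omega\ge1/2$. The function $f(x)=\widehat\G(\xi x)/t$ satisfies $|f|\le1$ and $|\mathbb Ef(Y_N)|=\omega$. So $|f(Y_N)|\ge1/4$ with probability at least $1/3$. By Parseval's identity, $|f|\ge1/4$ at no more than $16p/t$ points. Hence $D\ge\frac13\log(t/16)-1\ge\frac16\log t$, a contradiction.
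\end{proof}

For comparison, if $p=2^t-1$ and $\G$ is generated by $2$, then $|\widehat\G(1)|\ge t-O(1)$, while $t$ is of order $L\log L$.

\section{Applications : general sets}\label{s:app2}

\begin{proof}[Proof of Theorem \ref{t:PFR}]
We may assume that $\Gr$ is nontrivial. Let $\G$ be generated by $g$ modulo the exponent of $\Gr$. It has a relation of type $(z-g,1)$. Let $X$ have the members $U_Q$ and $U_{-Q}$ with equal probabilities. As above, $d(X)\le\frac32\log K$. Corollary \ref{c:structure} gives a subgroup $V$ with $d(X,U_V)\le C\log K$, where $C=C(g)$. In particular
$$
 K^{-2C}\le|V|/|Q|\le K^{2C}\,.
$$

Let $\pi$ be the projection onto $\Gr/V$. Then
$$
 d(X,U_V)=H(\pi(U_Q))+\tfrac12\log(|V|/|Q|)\,,
$$
so $H(\pi(U_Q))\le2C\log K$. Therefore some coset of $V$ contains a set $Q'\subseteq Q$ with $|Q'|\ge K^{-2C}|Q|$. Since
$$
 |\pi(Q)|\,|Q'|\le|Q+Q'|\le K|Q|\,,
$$
the set $Q$ meets at most $K^{2C+1}$ cosets of $V$.
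\end{proof}

In \cite{GGMT2} the exponent of $K$ grows as the cube of the torsion. Taking $g=2$, we remove this dependence for cones.

\begin{corollary}
Let $p$ be an odd prime, and let $Q\subseteq\F_p^n$ be a nonempty set closed under multiplication by nonzero scalars. If $|Q+Q|\le K|Q|$, then $Q$ is covered by at most $K^C$ translates of a subspace of size at most $K^C|Q|$, where $C$ is an absolute constant.
\end{corollary}

\end{document}
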